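\documentclass[a4paper]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{enumitem}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{thm}[equation]{Theorem}
\theoremstyle{definition}
\newtheorem{rem}[equation]{Remark}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\F{\mathbb F}
\def\E{\mathcal E}
\def\ve{\varepsilon}
\def\vf{\varphi}
\newcommand{\Sol}{\operatorname{Sol}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\dive}{\operatorname{div}}
\newcommand{\bd}{\partial^{\min}}

\begin{document}

\title[Instability of minimal Martin boundaries]
{Instability of minimal Martin boundaries of solvable groups and solvmanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dimension of the minimal Martin boundary of a finitely presented metabelian group can depend on the Cayley graph. We also show that the minimal Martin boundary of the universal covering of a closed solvmanifold, with the action of the fundamental group, can depend on the Riemannian metric.
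\end{abstract}

\maketitle

\section{Introduction}

This article is about the extent to which a group determines its positive harmonic functions. Call a probability measure $\mu$ on a group $\Gamma$ \emph{admissible} if it is symmetric and its support is finite and generates $\Gamma$. A function $h$ on $\Gamma$ is \emph{$\mu$-harmonic} if $h=P_\mu h$, where
\begin{align*}
 P_\mu h(\gamma)=\sum_s\mu(s)h(\gamma s).
\end{align*}
A positive harmonic function is \emph{minimal} if the only positive harmonic functions below it are its multiples. The minimal ones with $h(e)=1$ form the \emph{minimal Martin boundary} $\bd(\Gamma,\mu)$. It carries the topology of pointwise convergence, and $\Gamma$ acts on it by left translation followed by normalization. Every positive harmonic function is an integral over it in a unique way. The same definitions give the $\Gamma$-space $\bd(M,g)$ for a normal covering $M$ of a closed Riemannian manifold $(M_0,g)$ with group $\Gamma$.

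The stability problem asks whether these spaces depend on $\mu$ or $g$. Without a group action, even the Liouville property is unstable, by Lyons \cite{Ly}. With a group action, the classical cases are stable. The boundary is a point for nilpotent groups \cite{Ma,LS} and the Gromov boundary for non-elementary hyperbolic groups \cite{An}.

We study the problem for solvable groups. Polycyclic groups of exponential growth have non-constant positive harmonic functions, by Bougerol and \'Elie \cite{BE}. Woess points out that a description of the minimal ones is missing for these groups \cite[(6.4)]{Wo}. Descriptions are known for natural random walks on lamplighter groups \cite{Wo,BW} and for the Lie group $\Sol$ \cite{BSW}. There the boundary is made of the boundaries of trees or hyperbolic planes on which the group acts, and this suggests that it is always a geometric object attached to the group. We show that it is not.

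\subsection{Main results}
For a finite symmetric generating set $S$ of $\Gamma$, we write $\bd(\Gamma,S)$ for the boundary of the uniform measure on $S$.

\begin{theo}\label{thA}
For each $d\ge1$, there is a finitely presented metabelian group $\Gamma$ with finite symmetric generating sets $S_0$ and $S_1$ such that $\bd(\Gamma,S_0)$ has topological dimension zero, whereas $\bd(\Gamma,S_1)$ contains a homeomorphic copy of $[0,1]^d$.
\end{theo}

In the next two results, $\Gamma$ is a lattice in $M=\Sol\times\Sol$. Thus $\Gamma$ is polycyclic and $M_0=\Gamma\backslash M$ is a closed aspherical manifold of dimension six. Let $g_0$ be its standard locally homogeneous metric.

\begin{theo}\label{thB}
There are such a lattice $\Gamma$, a subgroup $A\cong\Z^2$ of $\Gamma$, and a smooth Riemannian metric $g_1$ on $M_0$ such that $A$ has at most nine fixed points in $\bd(M,g_0)$, but fixes an arc in $\bd(M,g_1)$ pointwise. In particular, there is no $\Gamma$-equivariant bijection between the two boundaries.
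\end{theo}

\begin{theo}\label{thC}
For $\Gamma$ and $A$ as in Theorem \ref{thB}, there is an admissible measure $\mu$ on $\Gamma$ such that $A$ fixes an arc in $\bd(\Gamma,\mu)$ pointwise.
\end{theo}

Thus the minimal harmonic functions of a polycyclic covering cannot be described in terms of its group alone. Nor can those of an admissible random walk on a polycyclic lattice be read off from Brownian motion on the ambient Lie group.

\begin{rem}
We do not determine all minimal harmonic functions for $S_1$, $g_1$, or $\mu$, and we do not decide whether the boundaries in Theorem \ref{thB} are homeomorphic when the action is ignored. Our results make no claim about bounded harmonic functions.
\end{rem}

\subsection{Related results and methods}
Benjamini and Revelle showed that Green functions and recurrence of subsets are unstable on lamplighter groups \cite{BR}. Gou\"ezel obtained unexpected Martin boundaries for measures of infinite support \cite{Go}. Closest to our results is the work of Dussaule and Gekhtman on relatively hyperbolic groups \cite{DG}. At the spectral radius, an Abelian parabolic subgroup contributes a sphere or a point to the Martin boundary, depending on the measure. A direct product with $\Z$ turns this into a statement about harmonic functions. This source of instability requires a non-amenable group.

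Our cubes also consist of exponentials on an Abelian subgroup $A$, as in Ney and Spitzer \cite{NS} and in \cite{DG}. We let the process follow the cosets of $A$ and leave them only rarely. The task is to show that excursions from $A$ are a less efficient way of travelling along $A$ than staying in $A$. Neither hyperbolicity nor a spectral gap is available for this. We use Agmon's method of exponential weights \cite{Ag} instead. The gradient of our weight is controlled by a Hardy inequality, and the product formula for a global field makes its slope smaller on all other cosets than on $A$.

\subsection{Structure of the article}
In Section \ref{secab}, we obtain minimal harmonic functions from the first return to an Abelian subgroup. Section \ref{secrw} contains a general construction of admissible measures to which this applies. We prove Theorem \ref{thA} in Section \ref{secba} and Theorems \ref{thB} and \ref{thC} in Section \ref{secso}. The letter $C$ denotes positive constants whose value may change.

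\section{Abelian subgroups and minimal harmonic functions}
\label{secab}

Let $\mu$ be a symmetric probability measure on a countable group $\Gamma$ whose support, finite or not, generates $\Gamma$. Denote its random walk by $(X_n)$ and its Green function by $G_\mu$. Let $A\cong\Z^k$ be a subgroup of $\Gamma$, and let $\nu(a)$ be the probability that the walk from $e$ returns to $A$ and does so first at $a$. For $\theta\in A^*=\Hom(A,\R)$, set $\hat\nu(\theta)=\sum_a\nu(a)e^{\theta(a)}$. Then
\begin{align}\label{renew}
 \sum_{a\in A}G_\mu(e,a)e^{\theta(a)}=\sum_{n\ge0}\hat\nu(\theta)^n.
\end{align}
For a positive harmonic function $h$, the \emph{$h$-process} is the Markov chain which moves from $\gamma$ to $\gamma s$ with probability $\mu(s)h(\gamma s)/h(\gamma)$. Recall that $h$ is minimal if and only if the bounded harmonic functions of the $h$-process are constant.

\begin{lem}\label{lemmin}
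Let $\tau\ge0$ be the hitting time of $A$. If $\hat\nu(\theta)=1$, then
\begin{align*}
 h_\theta(\gamma)=E_\gamma[e^{\theta(X_\tau)};\tau<\infty]
\end{align*}
is a fixed point of $A$ in $\bd(\Gamma,\mu)$. The map $\theta\mapsto h_\theta$ is continuous and injective on $\{\hat\nu=1\}$.
\end{lem}

\begin{proof}
We have $h_\theta(e)=1$ and $h_\theta(a\gamma)=e^{\theta(a)}h_\theta(\gamma)$ for $a\in A$. The equation $P_\mu h_\theta=h_\theta$ holds off $A$ by the Markov property, and on $A$ since $\hat\nu(\theta)=1$. By irreducibility, $h_\theta$ is finite and positive.

By the definition of $h_\theta$, the $h_\theta$-process hits $A$ almost surely from every point. Its successive visits form the irreducible random walk on $A$ with law $e^\theta\nu$. A bounded harmonic function of the $h_\theta$-process is therefore constant on $A$, by the Choquet--Deny theorem, and hence on $\Gamma$. Thus $h_\theta$ is minimal.

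Injectivity is clear. If $\theta_j\to\theta$ in $\{\hat\nu=1\}$, then $\liminf h_{\theta_j}\ge h_\theta$ by Fatou's lemma. All these functions have integral one with respect to each $\mu^{*n}$. Hence $h_{\theta_j}\to h_\theta$ pointwise.
\end{proof}

\begin{cor}\label{corcube}
Suppose that $\hat\nu(0)<1$. Let $U\subseteq A^*$ be open and non-empty, and suppose that for each $\theta\in U$ there is $r(\theta)>0$ with $\hat\nu(r(\theta)\theta)=1$. Then the fixed point set of $A$ in $\bd(\Gamma,\mu)$ contains a copy of $[0,1]^{k-1}$.
\end{cor}

\begin{proof}
Since $\hat\nu$ is convex and $\hat\nu(0)<1$, the function $1/r$ is the restriction to $U$ of the Minkowski functional of the convex set $\{\hat\nu\le1\}$. It is finite on $U$, hence continuous there. Restrict $\theta\mapsto h_{r(\theta)\theta}$ to a small cube in $U$ which lies in an affine hyperplane not containing $0$.
\end{proof}

\section{Hardy weights and random walks}
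\label{secrw}

Let $\Gamma$ be finitely generated. Write $\partial_su(\gamma)=u(\gamma s)-u(\gamma)$. For admissible $\mu$ and finitely supported $u$ and $v$, set
\begin{align*}
 \E_\mu(u,v)=\langle u-P_\mu u,v\rangle,\qquad
 \E_\mu(u)=\E_\mu(u,u)=\frac12\sum_s\mu(s)\|\partial_su\|^2,
\end{align*}
with the inner product of $\ell^2(\Gamma)$. We call a bounded function $W\ge0$ on $\Gamma$ a \emph{Hardy weight} if $\sum Wu^2\le C\E_\mu(u)$ for all finitely supported $u$. This does not depend on $\mu$, since the forms $\E_\mu$ are pairwise comparable. Finite sums and right translates of Hardy weights are Hardy weights.

Let $A\cong\Z^k$ be a subgroup. We consider functions $\rho_\theta\colon\Gamma\to\R$, depending linearly on $\theta\in A^*$, with the following properties:
\begin{enumerate}[label=(R\arabic*)]
\item\label{r1}
$\rho_\theta(a\gamma)=\theta(a)+\rho_\theta(\gamma)$ for all $a\in A$ and $\gamma\in\Gamma$;
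\item\label{r2}
$(\partial_s\rho_\theta)^2$ is a Hardy weight for all $\theta\in A^*$ and $s\in\Gamma$;
\item\label{r3}
there are an admissible measure $\alpha$ on $A$ and $\theta_0\in A^*$ such that
\begin{align*}
 \sup_{\gamma\notin A}q_{\theta_0}(\gamma)<q_{\theta_0}(e),
 \quad\text{where}\quad
 q_\theta=\frac12\sum_s\alpha(s)(\partial_s\rho_\theta)^2.
\end{align*}
\end{enumerate}
It suffices to check \ref{r2} for $s$ in a symmetric generating set.

\begin{thm}\label{thmrw}
Assume \ref{r1}--\ref{r3}. Then there is an admissible measure $\mu$ on $\Gamma$ such that the fixed point set of $A$ in $\bd(\Gamma,\mu)$ contains a copy of $[0,1]^{k-1}$. If $\alpha$ has rational values, then $\mu$ can be chosen to have rational values.
\end{thm}

\begin{proof}
The functions $\partial_s\rho_\theta$ are bounded, so $q_\theta$ depends continuously on $\theta$ in the supremum norm. After rescaling $\theta_0$, we find a bounded open neighborhood $U$ of $\theta_0$ and numbers $b<1<b'$ such that
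\begin{align}\label{bb}
 q_\theta\le b\ \text{ on }\Gamma\setminus A
 \quad\text{and}\quad
 q_\theta\ge b'\ \text{ on }A
\end{align}
for all $\theta\in U$. By \ref{r2} and linearity, one Hardy weight dominates all $q_\theta$ with $\theta\in U$. In particular, $1_A$ is a Hardy weight. By left invariance, we also get
\begin{align}\label{trans}
 \sup u^2\le C\E_\mu(u)
\end{align}
for any admissible $\mu$, with $C$ depending on $\mu$.

Fix an admissible measure $\sigma$ with rational values and $\sigma(e)\ge1/2$. The measure we seek is
\begin{align*}
 \mu=(1-\ve^2)\alpha+\ve^2\sigma^{*T},
\end{align*}
where $T$ is large and $\ve>0$ is a small rational number.

\begin{lem}\label{lemV}
There are $T\ge1$ and $b_2<1$ such that the following holds for all sufficiently small $\ve$ and all $\theta\in U$. If $u$ is finitely supported and vanishes on $A$, then
\begin{align*}
 \sum Vu^2\le b_2\,\E_\mu(u),
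 \quad\text{where}\quad
 V=\sum_s\mu(s)\big(\cosh(\ve\partial_s\rho_\theta)-1\big).
\end{align*}
\end{lem}

\begin{proof}
The spectrum of $P=P_\sigma$ lies in $[0,1]$, and there we have
\begin{align*}
 (1-x^T)^2\le1-x^T
 \quad\text{and}\quad
 (1-x)x^{2T}\le(1-x^T)/T.
\end{align*}
Let $w=q_\theta1_{\Gamma\setminus A}$ and write $u=(u-P^Tu)+P^Tu$. We use \eqref{bb} for the first term and the Hardy inequality for the second to get
\begin{align*}
 \|\sqrt w\,u\|
 \le\sqrt b\,\|u-P^Tu\|+\big(C\E_\sigma(P^Tu)\big)^{1/2}
 \le\big(\sqrt b+\sqrt{C/T}\big)\,\E_{\sigma^{*T}}(u)^{1/2},
\end{align*}
where $C$ does not depend on $T$ or $\theta$. Fix $T$ such that $b_1=(\sqrt b+\sqrt{C/T})^2<1$.

By \ref{r2} and the Taylor expansion of $\cosh$, we have $V\le\ve^2q_\theta+\ve^4W$ for a Hardy weight $W$ which does not depend on $\ve\le1$ or $\theta\in U$. Since $u$ vanishes on $A$,
\begin{align*}
 \sum Vu^2\le(b_1+C\ve^2)\,\ve^2\E_{\sigma^{*T}}(u)\le(b_1+C\ve^2)\,\E_\mu(u).
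\end{align*}
This gives the claim with $b_2=(1+b_1)/2$.
\end{proof}

\begin{lem}\label{lemfin}
For such $T$ and $\ve$, we have $\hat\nu(\ve\theta)<\infty$ for all $\theta\in U$.
\end{lem}

\begin{proof}
Let $\rho=\ve\rho_\theta$. By the symmetry of $\mu$ and the inequality $2u(\gamma)u(\gamma s)\le u(\gamma)^2+u(\gamma s)^2$,
\begin{align*}
 \E_\mu(e^{-\rho}u,e^\rho u)
 =\|u\|^2-\sum_{\gamma,s}\mu(s)u(\gamma)u(\gamma s)\cosh\partial_s\rho(\gamma)
 \ge\E_\mu(u)-\sum Vu^2.
\end{align*}
Fix $s\notin A$ and let $D\subseteq\Gamma\setminus A$ be a finite set containing $s$. Let $G_D$ be the Green function of the walk killed outside $D$, and set $u=e^\rho G_D(\cdot,s)$. Then the left hand side above equals $e^{\rho(s)}u(s)$. By Lemma \ref{lemV} and \eqref{trans},
\begin{align*}
 \sup u^2\le C\E_\mu(u)\le Ce^{\rho(s)}u(s).
\end{align*}
Hence $u$ is bounded independently of $D$, and $G_{\Gamma\setminus A}(\cdot,s)\le Ce^{-\rho}$. Together with \ref{r1}, this yields
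\begin{align*}
 \nu(a)=\mu(a)+\sum_{s,s'\notin A}\mu(s)\,G_{\Gamma\setminus A}(s,as')\,\mu(s')\le Ce^{-\ve\theta(a)}.
\end{align*}
Since $U$ is open, we may apply this bound to the vertices of a small cube about $\theta$. We conclude that $\nu(a)e^{\ve\theta(a)}$ decays exponentially.
\end{proof}

\begin{lem}\label{lemzero}
We have $\hat\nu(0)<1$.
\end{lem}

\begin{proof}
Let $Q\subseteq A$ and $D\supseteq Q$ be finite, and set $u=G_D1_Q$. Since $1_A$ is a Hardy weight, $\E_\mu(u)=\sum_Qu\le(C|Q|\E_\mu(u))^{1/2}$. Hence $\sum_Qu\le C|Q|$, and therefore
\begin{align*}
 \sum_{a,a'\in Q}G_\mu(a,a')\le C|Q|.
\end{align*}
Taking large cubes for $Q$, we obtain $\sum_aG_\mu(e,a)\le C$. Now use \eqref{renew}.
\end{proof}

Finally, $\nu\ge(1-\ve^2)\alpha$. For small $\ve$ and all $\theta\in U$, \eqref{bb} therefore gives
\begin{align*}
 \hat\nu(\ve\theta)\ge(1-\ve^2)\sum_a\alpha(a)\cosh(\ve\theta(a))\ge(1-\ve^2)(1+b'\ve^2)>1.
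\end{align*}
By Lemma \ref{lemfin} and dominated convergence, $r\mapsto\hat\nu(r\theta)$ is continuous on $[0,\ve]$. By Lemma \ref{lemzero}, it takes the value $1$. Hence Corollary \ref{corcube} applies.
\end{proof}

\section{Finitely presented metabelian groups}
\label{secba}

\subsection{Baumslag's group}
Let $R=\F_2[t,t^{-1},(1+t)^{-1}]$, let $A\cong\Z^2$ be its group of units, and let $B=R\rtimes A$, with product $(x,a)(x',a')=(x+ax',aa')$. The group $B$ is metabelian and finitely presented \cite{Ba,BNW}.

For $i\in\{0,1,\infty\}$, let $K_i$ be the completion of $\F_2(t)$ at the place $t=i$, and set $\chi_i(x)=\log_2|x|_i$, with $\chi_i(0)=-\infty$. Then $\chi=(\chi_0,\chi_1,\chi_\infty)$ identifies $A$ with the lattice of integer triples with sum zero. A non-zero $x\in R$ is a unit times a polynomial prime to $t(1+t)$, and $\sum_i\chi_i(x)$ is the degree of that polynomial. Thus
\begin{align}\label{prodf}
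 \chi_0(x)+\chi_1(x)+\chi_\infty(x)\ge0\quad\text{for }x\in R\setminus\{0\}.
\end{align}
Let $\Delta\subseteq A$ consist of the six elements with $\chi(a)=e_i-e_j$, $i\ne j$. Let $\mu_0$ be the uniform measure on the symmetric generating set
\begin{align*}
 \{(u+au',a)\mid u,u'\in\F_2,\ a\in\Delta\}.
\end{align*}

We use the horocyclic product $Y$ of three trees from \cite{BNW}. A vertex is a triple of closed balls $D_i\subseteq K_i$ of radii $2^{m_i}$, where the integers $m_i$ have sum zero. Its twelve neighbors arise by replacing one ball by the next larger one and another ball by one of its two halves. The graph $Y$ is connected. Indeed, one can reach any triple of radii, and one can replace $D_i$ by any ball of the same radius by enlarging it at the expense of $D_j$ and shrinking it again. The groups $K_i$ act on $Y$ by translations.

Send $(x,a)\in B$ to the triple of balls of radii $|a|_i$ about $x$. This map takes the $\mu_0$-random walk to the simple random walk on $Y$, and so it is onto. Its fibers are the cosets $\gamma\F_2$, and functions of the form $P_{\mu_0}f$ are constant on them. Hence the $\mu_0$-harmonic functions on $B$ are exactly the lifts of the harmonic functions on $Y$.

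\subsection{A boundary of dimension zero}
The following auxiliary result is an analog, for three trees, of results in \cite{Wo,BW}.

\begin{prop}\label{propzero}
The space $\bd(B,\mu_0)$ has dimension zero.
\end{prop}

The radii $m=(m_i)$ perform the random walk with the six steps $e_i-e_j$.

\begin{lem}\label{lemcone}
Let $I\subseteq\{0,1,\infty\}$ have one or two elements. Up to a factor, this walk, killed outside the cone $\{m_i\le0\text{ for all }i\in I\}$, has only one positive harmonic function.
\end{lem}

\begin{proof}
With two of the $m_i$ as coordinates, the steps are $\pm(1,0)$, $\pm(0,1)$, and $\pm(1,-1)$. For $|I|=2$, we use the theorem of Bouaziz, Mustapha, and Sifi \cite{BMS}: a centered elliptic random walk of finite range on $\Z^n$, killed at the boundary of an orthant, has a unique positive harmonic function, up to a factor.

For $|I|=1$, we may take the cone to be $\{(j,l)\mid j\ge1\}$. The translate in $l$ of a positive harmonic function is bounded by a multiple of that function. Hence a minimal one has the form $z^l\vf(j)$, where $z>0$, $\vf(0)=0$, and
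\begin{align*}
 (6-w)\vf(j)=(1+1/z)\vf(j+1)+(1+z)\vf(j-1),\qquad w=z+1/z.
\end{align*}
Such a $\vf$ changes sign unless $6-w\ge2\sqrt{2+w}$. Since $w\ge2$, we get $z=1$, and then $\vf$ is linear.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propzero}]
Let $h$ be a minimal harmonic function on $Y$, and let $Q_p$ be the law of the $h$-process $(X_n)$ starting at $p$. Shift invariant events have probability zero or one, independently of $p$. Let $I$ be the set of $i$ such that $m_i(X_n)\to-\infty$ almost surely. Then $|I|\le2$. For $i\in I$, consecutive balls $D_i(X_n)$ are nested and their radii tend to zero. So they converge to a point $\xi_i\in K_i$, which is almost surely constant. We claim that $I$ and $\xi=(\xi_i)_{i\in I}$ determine $h$ up to a factor.

Let $j\notin I$. The transition probabilities of the $h$-process are bounded below, by the Harnack inequality, and hence $\limsup m_j(X_n)=\infty$ almost surely. Translation by $b\in K_j$ fixes all vertices with $2^{m_j}\ge|b|_j$. The positive martingale $h(X_n+b)/h(X_n)$ thus equals one infinitely often, and so converges to one. Fatou's lemma gives $h(p+b)\ge h(p)$ for all $p$. Since $b+b=0$, we conclude that $h$ is $K_j$-invariant. If $I=\emptyset$, it follows that $h$ is a positive harmonic function of a recurrent walk on $\Z^2$, hence constant.

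Suppose that $I\ne\emptyset$. After a translation, $\xi=0$. Let $O_i$ be the unit ball about $0$ in $K_i$, let $O=\prod_{i\in I}O_i$, and let $Y_O$ be the set of vertices with $D_i\subseteq O_i$ for all $i\in I$. Let $N$ be the event that $m_i(X_n)\le0$ for all $i\in I$ and $n\ge0$, and set
\begin{align*}
 u(p)=h(p)Q_p[N],\qquad\bar u(p)=\int_Ou(p+b)\,db.
\end{align*}
Then $u$ vanishes off $Y_O$. With $P$ the transition operator of $Y$, the quotient $P^nu(p)/h(p)$ is the $Q_p$-probability that the inequalities defining $N$ hold from time $n$ on. Hence $P^nu\to h$.

On $Y_O$, the function $\bar u$ is invariant under $O$ and the $K_j$ with $j\notin I$, so it depends only on $m$. It is non-zero and harmonic for the killed walk. By Lemma \ref{lemcone}, it is unique up to a factor. For the claim, it remains to recover $u$ from $\bar u$.

For $p\in Y_O$, consider the finite measure
\begin{align*}
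 \int_Oh(p+b)\,Q_{p+b}\big[\{(X_n+b)_{n\ge0}\in\cdot\,\}\cap N\big]\,db
\end{align*}
on paths in $Y_O$ starting at $p$. It gives mass $12^{-n}\bar u(p_n)$ to the cylinder of a path $p=p_0,\dots,p_n$, and so it is determined by $\bar u$. The distribution of the limit point of the path under this measure is $u(p+b)\,db$. The density is locally constant in $b$, so $\bar u$ determines $u(p)$. This proves the claim.

Therefore the set of points of $\bd(B,\mu_0)$ with a given $I$, if non-empty, is a continuous injective image of $\prod_{i\in I}K_i$. Hence $\bd(B,\mu_0)$ is a countable union of compact sets of dimension zero. The countable sum theorem of dimension theory completes the proof.
\end{proof}

\subsection{A boundary containing an arc}

\begin{prop}\label{proparc}
There is an admissible measure $\mu_1$ on $B$ with rational values such that $\bd(B,\mu_1)$ contains an arc.
\end{prop}

\begin{proof}
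We check \ref{r1}--\ref{r3}. Write $\theta\in A^*$ as $\sum c_i\chi_i$ with $\sum c_i=0$, and set
\begin{align*}
 \beta_i(x,a)=\max\{\chi_i(x),\chi_i(a)\},\qquad\rho_\theta=\sum c_i\beta_i.
\end{align*}
Then \ref{r1} is clear.

The number $2^{\beta_i}$ is the radius of the smallest ball containing $0$ and $D_i$. Let $\Omega_i\subseteq B$ be the set where $0\in D_i$. Off $\Omega_i$, a step of the $\mu_0$-walk does not change $\beta_i$. On $\Omega_i$, it changes $\beta_i$ by $1$, $-1$, or $0$, with respective probabilities $1/3$, $1/6$, and $1/2$. Hence $v=2^{-\beta_i/2}$ satisfies
\begin{align*}
 v-P_{\mu_0}v=\frac{3-2\sqrt2}6\,1_{\Omega_i}v.
\end{align*}
For any positive function $v$, we have $\E_{\mu_0}(u)\ge\sum u^2(v-P_{\mu_0}v)/v$. Thus $1_{\Omega_i}$ is a Hardy weight, and \ref{r2} follows.

For \ref{r3}, let $\alpha$ be uniform on $\Delta$, and let $\theta_0$ have the coefficients $(c_0,c_1,c_\infty)=(2,-1,-1)$. Given $\gamma=(x,a)$, let $p_i$ and $p_i'$ be the truth values, in $\{0,1\}$, of $\chi_i(x)\le\chi_i(a)$ and $\chi_i(x)<\chi_i(a)$. If $\chi(s)=e_i-e_j$, then $\partial_s\rho_{\theta_0}(\gamma)=c_ip_i-c_jp_j'$. Therefore
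\begin{align*}
 12\,q_{\theta_0}(\gamma)
 =\sum_{j=1,\infty}\big((2p_0+p_j')^2+(p_j+2p_0')^2\big)
 +(p_1-p_\infty')^2+(p_\infty-p_1')^2.
\end{align*}
For $x=0$, this equals $36$. For $x\ne0$, at least one $p_j'$ vanishes, by \eqref{prodf}. Then the sum is at most $9+9+9+4+1+1=33$. Now Theorem \ref{thmrw} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thA}]
For $j=0,1$, let $\bar\mu_j$ be the measure on $B^d$ which picks a factor uniformly and makes a $\mu_j$-step in it. By Picardello and Woess \cite{PW}, the minimal $\bar\mu_j$-harmonic functions are exactly the products of minimal positive eigenfunctions of $P_{\mu_j}$ on the factors whose eigenvalues have mean one. Since $B$ is amenable, $P_{\mu_j}$ has spectral radius one, and so each of these eigenvalues is at least one. Hence
\begin{align*}
 \bd(B^d,\bar\mu_j)=\bd(B,\mu_j)^d.
\end{align*}
By Propositions \ref{propzero} and \ref{proparc}, this space has dimension zero for $j=0$ and contains $[0,1]^d$ for $j=1$.

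It remains to pass to uniform measures. Let $n$ be a common denominator of the values of $\bar\mu_0$ and $\bar\mu_1$. Let $H$ be a finite elementary Abelian $2$-group with at least $n$ elements, and let $\Gamma=B^d\times H$. For $s\ne e$, choose subsets $H_{j,s}=H_{j,s^{-1}}$ of $H$ with $n\bar\mu_j(s)$ elements. Then
\begin{align*}
 S_j=\{(s,f)\mid s\ne e,\ f\in H_{j,s}\}\cup\{(e,f)\mid f\ne0\}
\end{align*}
is a finite symmetric generating set of $\Gamma$.

Let $h$ be minimal harmonic for $S_j$. Since $H$ is central, the translate of $h$ by $f\in H$ is harmonic and bounded by a multiple of $h$. It is therefore proportional to $h$, and equal to $h$ because $f$ has finite order. So all positive harmonic functions descend to $B^d$. There the walk is the $\bar\mu_j$-walk up to a change of the holding probability. Hence $\bd(\Gamma,S_j)=\bd(B^d,\bar\mu_j)$.
\end{proof}

\section{Solvmanifolds}
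\label{secso}

\subsection{The homogeneous metric}
We view $\Sol$ as $\R^3$ with the product
\begin{align*}
 (x,y,z)(x',y',z')=(x+e^zx',\,y+e^{-z}y',\,z+z')
\end{align*}
and the left invariant metric $e^{-2z}dx^2+e^{2z}dy^2+dz^2$. Let
\begin{align*}
 L=\{(m+n\sqrt2,\,m-n\sqrt2)\mid m,n\in\Z\}
 \quad\text{and}\quad
 \ell=\ln(3+2\sqrt2).
\end{align*}
Then $\Lambda=L\rtimes\ell\Z$ is a lattice in $\Sol$, and
\begin{align}\label{norm}
 |xy|\ge1\quad\text{for }(x,y)\in L\setminus\{0\}.
\end{align}
Let $\Gamma=\Lambda\times\Lambda$ and $A=\ell\Z\times\ell\Z$. We use coordinates $(x_j,y_j,z_j)$, $j=1,2$, on $M$, write $z=(z_1,z_2)$, and identify $A^*$ with $\R^2$ by $\theta(a)=\theta\cdot z(a)$.

\begin{prop}\label{propnine}
The group $A$ has at most nine fixed points in $\bd(M,g_0)$.
\end{prop}

\begin{proof}
By Freire \cite{Fr}, a minimal harmonic function on a product of two complete manifolds with Ricci curvature bounded below is a product of minimal positive eigenfunctions of the factors, with opposite eigenvalues. Since $\Lambda$ is amenable, the bottom of the spectrum of $\Sol$ is zero. So both eigenvalues vanish. By Brofferio, Salvatori, and Woess \cite{BSW}, a minimal harmonic function on $\Sol$ is a multiple of one of
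\begin{align}\label{kern}
 1,\qquad((x-\xi)^2+e^{2z})^{-1/2},\qquad((y-\xi)^2+e^{-2z})^{-1/2},
\end{align}
where $\xi\in\R$. Translation by $(0,0,\ell)$ fixes only the rays of the constant function and of the two functions with $\xi=0$.
\end{proof}

\subsection{The weight}
If $h>0$ is harmonic, then $\dive\nabla\ln h=-|\nabla\ln h|^2$, and integration by parts gives $\int|\nabla\ln h|^2u^2\le4\int|\nabla u|^2$. We apply this to the functions \eqref{kern} with $\xi=0$ on both factors. For compactly supported $u$, we obtain
\begin{align}\label{hardy}
 \int_MWu^2\le C\int_M|\nabla u|^2,\qquad
 W=\sum_{j=1,2}\Big(\frac{e^{2z_j}}{x_j^2+e^{2z_j}}+\frac{e^{-2z_j}}{y_j^2+e^{-2z_j}}\Big).
\end{align}
The function $\ln W$ is Lipschitz, so $W$ changes by at most a bounded factor over bounded distances. For $\theta\in\R^2$, let
\begin{align*}
 \rho_\theta=\frac12\sum_{j=1,2}\theta_j\big(\max\{z_j,\ln|x_j|\}+\min\{z_j,-\ln|y_j|\}\big).
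\end{align*}
This function is Lipschitz, and
\begin{align}\label{rho}
 \rho_\theta(ap)=\theta(a)+\rho_\theta(p)\ \text{ for }a\in A,
 \qquad|\nabla\rho_\theta|^2\le C|\theta|^2W.
\end{align}

Let $F$ be the flat on which all $x_j$ and $y_j$ vanish. Its translates under $\Gamma$ are the flats on which the pairs $(x_j,y_j)$ are constant and belong to $L$. On $F$, we have $\rho_\theta=\theta\cdot z$. If $(x_j,y_j)\in L\setminus\{0\}$, then $z_j>\ln|x_j|$ and $z_j<-\ln|y_j|$ exclude each other, by \eqref{norm}. Hence, on any translate of $F$ other than $F$,
\begin{align}\label{half}
 |\partial\rho_\theta/\partial z_j|\le|\theta_j|\ \text{ for both }j,
 \qquad
 |\partial\rho_\theta/\partial z_j|\le|\theta_j|/2\ \text{ for at least one }j.
\end{align}
Moreover, $W\ge1/2$ wherever one of these derivatives is non-zero.

\begin{proof}[Proof of Theorem \ref{thC}]
Restrict $\rho_\theta$ and $W$ to $\Gamma$. By \eqref{rho}, we have \ref{r1} and $(\partial_s\rho_\theta)^2\le CW$, with $C$ depending on $s$ and $\theta$.

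Choose $\vf\in C_c^\infty(M)$ whose $\Gamma$-translates form a partition of unity, with $\vf=1$ near $e$. For finitely supported $u$ on $\Gamma$, apply \eqref{hardy} to $\sum_\gamma u(\gamma)\vf(\gamma^{-1}\cdot)$. This shows that $W$ is a Hardy weight on $\Gamma$, so \ref{r2} holds.

Let $\alpha$ be uniform on $(\pm\ell,0)$ and $(0,\pm\ell)$, and let $\theta_0=(1,1)$. By \eqref{half}, $q_{\theta_0}\le\frac58q_{\theta_0}(e)$ off $A$. This is \ref{r3}, and Theorem \ref{thmrw} applies.
\end{proof}

\subsection{The second metric}
The image of $F$ in $M_0$ is an embedded flat torus $Z$. Left invariant vector fields trivialize its normal bundle. Hence it has a tubular neighborhood $Z\times B_5$, where $B_r\subseteq\R^4$ is the ball of radius $r$ about $0$. Fix a metric $g_*$ on $M_0$ which is the Euclidean product metric on $Z\times B_4$. From now on, gradients and integrals refer to $g_*$. This only changes the constants in \eqref{hardy} and \eqref{rho}.

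The components of the preimage of $Z\times\bar B_3$ in $M$ will be called \emph{tubes}. They have coordinates $(z,w)\in\R^2\times\bar B_3$, where $z$ is the coordinate of the foot point on the central flat. Let $K$ be the tube about $F$, and let $M'$ be the complement of the union of all tubes.

Let $c\colon M_0\to(0,1]$ be a smooth function which equals $1$ outside $Z\times B_3$ and depends only on $|w|$ inside. We set $g_1=c^{1/2}g_*$. Since $\dim M=6$, the Dirichlet integral of $g_1$ is
\begin{align*}
 \E(u)=\int_Mc|\nabla u|^2.
\end{align*}
Let $\lambda>0$ be the infimum of $\int c|\nabla\vf|^2/\int c\vf^2$ over $\vf\in H_0^1(B_3)$. We can make $\lambda$ as small as we like by taking $c=1$ on $B_1$ and $c$ small on $B_{5/2}\setminus B_{3/2}$.

Choose a smooth map $M_0\to M_0$ which is the identity outside $Z\times B_4$, moves points radially inside, and collapses $Z\times B_3$ to $Z$. Let $\Phi$ be its lift to $M$ which fixes $F$ pointwise. Then $\Phi$ commutes with $\Gamma$ and has bounded displacement. Set $\psi_\theta=\rho_\theta\circ\Phi$ and
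\begin{align*}
 U=\{\theta\in\R^2\mid\lambda<|\theta|^2<5\lambda/4\ \text{ and }\ \theta_j^2>|\theta|^2/3\text{ for }j=1,2\}.
\end{align*}

\begin{lem}\label{lemag}
If $\lambda$ is sufficiently small, then
\begin{align*}
 \int_Mc|\nabla\psi_\theta|^2u^2\le\frac{63}{64}\,\E(u)
\end{align*}
for all $\theta\in U$ and $u\in C_c^\infty(M\setminus K)$.
\end{lem}

\begin{proof}
In this proof, constants do not depend on $c$. Let $O=B_4\setminus\bar B_3$. Since $O$ is connected, there is a linear extension operator from $O$ to $B_4$ which is bounded both for the $L^2$-norm and for the $L^2$-norm of the gradient. Applying it in each cross section, we extend $u|_{M'}$ to a compactly supported function on $M$ whose Dirichlet integral for $g_*$ is at most $C\int_{M'}|\nabla u|^2$. Since $c=1$ on $M'$, \eqref{hardy} gives
\begin{align}\label{out}
 \int_{M'}Wu^2\le C\E(u).
\end{align}
By \eqref{rho}, the contribution of $M'$ to the integral in question is thus at most $C\lambda\E(u)$.

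On a given cross section, let $\bar u(r)$ be the quadratic mean of $u$ over the sphere $|w|=r$. Replacing $u$ by $\bar u$ preserves $\int cu^2$ and does not increase $\int c|\nabla_wu|^2$. We apply the definition of $\lambda$ to $\bar u-\bar u(3)$ and estimate $\bar u(3)$ by the trace inequality on $O$. Since $c\le1$, we get
\begin{align}\label{cross}
 \lambda\int_{B_3}cu^2\le\frac{31}{30}\int_{B_3}c|\nabla_wu|^2+C\lambda\int_O(u^2+|\nabla_wu|^2).
\end{align}
On a tube other than $K$, the function $\psi_\theta$ depends only on $z$, and \eqref{half} gives
\begin{align*}
 |\nabla\psi_\theta|^2\le\frac34|\theta|^2\le\frac{15}{16}\lambda.
\end{align*}
We integrate \eqref{cross} over those $z$ at which $\nabla\psi_\theta\ne0$. For these, $W\ge1/C$ on $\{z\}\times O$. Summing over the tubes and using \eqref{out}, we arrive at
\begin{align*}
 \int_Mc|\nabla\psi_\theta|^2u^2\le\Big(\frac{31}{32}+C\lambda\Big)\E(u).
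\end{align*}
This proves the lemma.
\end{proof}

We fix $c$ such that Lemma \ref{lemag} holds, and allow constants to depend on it. Let $(X_t)$ be the Brownian motion of $g_1$ on $M$, and let $\tau\ge0$ be the hitting time of $K$. By \eqref{hardy}, $(X_t)$ is transient. Let $K_0\subseteq K$ be compact with $AK_0=K$.

\begin{lem}\label{lemhit}
For each $\theta\in U$, there is $C$ such that, for all $p\in M$,
\begin{align*}
 E_p[e^{\psi_\theta(X_\tau)};\tau<\infty]\le Ce^{Cd(p,K_0)}.
\end{align*}
\end{lem}

\begin{proof}
Let $k(p)=P_p[\tau<\infty,\ X_\tau\in K_0]$. We show first that $k\le Ce^{\psi_\theta}$.

Choose $\eta\in C_c^\infty(M)$ with $1_{K_0}\le\eta\le1$. Let $D_n$ be the complement of $K$ in the $n$-th member of an exhaustion of $M$ by bounded smooth domains. Let $k_n$ be $g_1$-harmonic on $D_n$ and equal to $\eta$ elsewhere. Then $0\le k_n\le1$ and $k\le\liminf k_n$. Set $v=k_n-\eta\in H_0^1(D_n)$ and $u=e^{-\psi_\theta}v$. By Lemma \ref{lemag},
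\begin{align*}
 \frac1{64}\E(u)
 &\le\int c\big(|\nabla u|^2-|\nabla\psi_\theta|^2u^2\big)\\
 &=\int c\langle\nabla v,\nabla(e^{-2\psi_\theta}v)\rangle
 =\int e^{-\psi_\theta}u\,\dive(c\nabla\eta).
\end{align*}
By \eqref{hardy} and the $\Gamma$-invariance of $\E$, the $L^2$-norm of $u$ on any unit ball is at most $C\E(u)^{1/2}$. Hence $\E(u)$ and these norms are bounded independently of $n$. Away from the support of $\eta$, the function $k_n=v$ is subharmonic, and the mean value inequality gives $k_n\le Ce^{\psi_\theta}$. Near the support of $\eta$, this bound is trivial. So $k\le Ce^{\psi_\theta}$.

The expectation in question is at most $C\sum_{a\in A}e^{\theta(a)}k(a^{-1}p)$. For each $\theta'\in U$, we have just seen that $k(a^{-1}p)\le Ce^{\psi_{\theta'}(p)-\theta'(a)}$. For each $a$, we use the best of these bounds among the four vertices $\theta'$ of a small square about $\theta$. The sum then converges, and the claim follows because the $\psi_{\theta'}$ are Lipschitz.
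\end{proof}

\subsection{Discretization}
To apply Section \ref{secab}, we use the discretization of Lyons and Sullivan \cite{LS}, in the form developed by Ballmann and Ledrappier \cite{BL} and Ballmann and Polymerakis \cite{BP}.

\begin{thm}[Theorems A, B, and 3.29 in \cite{BP}]\label{thmls}
Let $(M,g)$ be a transient normal covering of a closed Riemannian manifold with group $\Gamma$, and identify $\Gamma$ with an orbit. Then there is a symmetric probability measure $\mu$ on $\Gamma$ with full support such that
\begin{enumerate}
\item
off the diagonal, $G_\mu$ is a constant multiple of the restriction of the Green function of $M$;
\item
restriction defines a $\Gamma$-equivariant homeomorphism $\bd(M,g)\to\bd(\Gamma,\mu)$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thB}]
The assertion about $g_0$ is Proposition \ref{propnine}. Let $\mu$ be the measure from Theorem \ref{thmls} for $g_1$ and the orbit of $e$, and let $\nu$ be its first return measure on $A$. Fix $\theta\in U$ and consider the interval
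\begin{align*}
 J=\{r\in[0,1]\mid\hat\nu(r\theta)<1\}.
\end{align*}
We show that $0\in J$, that $1\notin J$, and that $J$ is open in $[0,1]$.

Let $f_r=e^{r\psi_\theta}1_K$ and $Gf_r(p)=E_p\int_0^\infty f_r(X_t)\,dt$. Translation by $a\in A$ multiplies both functions by $e^{r\theta(a)}$. By \eqref{renew}, Theorem \ref{thmls}, and the Harnack inequality,
\begin{align}\label{crit}
 r\in J\quad\Longleftrightarrow\quad Gf_r/f_r\text{ is bounded on }K.
\end{align}

Since $W$ is bounded below on $K$, \eqref{hardy} gives $\int_Ku^2\le C\E(u)$. As in Lemma \ref{lemzero}, it follows that the Green energy of $1_{QK_0}$ is at most $C|Q|$ for finite $Q\subseteq A$. Hence $\sum_aG_\mu(e,a)<\infty$, that is, $0\in J$.

Suppose that $1\in J$. Then $Gf_1$ is continuous, positive, and superharmonic. Let $\vf>0$ be the first Dirichlet eigenfunction on $B_3$ which defines $\lambda$, and set $v=e^{\theta\cdot z}\vf(w)$ on $K$. In the interior of $K$,
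\begin{align*}
 \dive(c\nabla v)=(|\theta|^2-\lambda)cv>0.
\end{align*}
The quotient $v/Gf_1$ is $A$-invariant and vanishes on $\partial K$. So it attains a positive maximum $m$ at an interior point. The subharmonic function $v-mGf_1$ has its maximum $0$ there and is negative on $\partial K$. This contradicts the strong maximum principle, and so $1\notin J$.

For openness, define a sub-Markov kernel $\Pi$ on $K$ by running Brownian motion for one unit of time and then until it hits $K$. Set
\begin{align*}
 t_n(r)=\sup_K\,(\Pi^nf_r)/f_r.
\end{align*}
Each $t_n$ is convex, and $t_{m+n}\le t_mt_n$. Since $M$ has bounded geometry, $d(X_0,X_1)$ has finite exponential moments of all orders, uniformly in the starting point. Lemma \ref{lemhit} and $A$-invariance therefore give $t_1(1)<\infty$. As $t_1(0)\le1$, all $t_n$ are finite on $[0,1]$, and hence upper semicontinuous there.

On $K$, the function $E_p\int_0^1f_r(X_t)\,dt$ is comparable to $f_r(p)$. By the strong Markov property, $Gf_r$ is thus comparable on $K$ to $s_r=\sum_{n\ge0}\Pi^nf_r$. If $t_n(r)<1$ for some $n$, then $s_r\le Cf_r$. Conversely, if $s_r\le Cf_r$, then
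\begin{align*}
 \Pi s_r=s_r-f_r\le(1-1/C)s_r,
\end{align*}
and so $t_n(r)\to0$. By \eqref{crit}, $J=\bigcup_n\{t_n<1\}$, which is open in $[0,1]$.

We conclude that $J=[0,r_0)$ for some $0<r_0\le1$. Fatou's lemma gives $\hat\nu(r_0\theta)\le1$, and equality holds because $r_0\notin J$. By Corollary \ref{corcube}, $A$ fixes an arc in $\bd(\Gamma,\mu)$ pointwise. By Theorem \ref{thmls}, the same is true in $\bd(M,g_1)$.
\end{proof}

\end{document}
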